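\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumb}{\sideset{}{^\flat}\sum}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bz}{\mathbf z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bm}{\mathbf m}
\newcommand{\bt}{\mathbf t}
\newcommand{\LL}{\mathcal L}
\newcommand{\QQ}{\mathcal Q}

\begin{document}
\title{The complete main term in the eighth moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the whole of the conjectured main term, with shifts, for the eighth moment of Dirichlet $L$-functions averaged over primitive characters, over moduli of size $Q$, and over a short piece of the critical line. The error term is smaller than the number of characters by a power of $\log Q$. The main new ingredient is an estimate that improves on the large sieve for the relevant Dirichlet polynomials of length $Q^2$, where the asymptotic large sieve stops working.
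\end{abstract}
\maketitle

\section{Introduction}

The $2k$-th moment of a unitary family of $L$-functions is expected to be a polynomial of degree $k^2$ in the logarithm of the conductor. Keating and Snaith \cite{KS} predicted the leading coefficient, and Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicted the entire polynomial. For the Riemann zeta function these predictions have been confirmed only for $k=1,2$.

More is known for Dirichlet $L$-functions when the modulus is also averaged. Huxley \cite{Hu} found upper bounds of the right order for $k\le4$. Conrey, Iwaniec and Soundararajan \cite{CIS} obtained the entire polynomial for $k=3$ with a short average on the critical line, and Chandee, Li, Matom\"aki and Radziwi\l\l{} \cite{CLMR6} removed that average. For $k=4$, with the short average, the leading term was found by Chandee and Li \cite{CL} under GRH, and unconditionally in \cite{CLMR8}. The error term there is $O(Q^2(\log Q)^{15+\varepsilon})$, which hides sixteen of the seventeen predicted terms. In this paper we obtain all of them.

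For an even primitive character $\chi$ modulo $q$ put
\[
\Lambda(\tfrac12+s,\chi)=(q/\pi)^{s/2}\,\Gamma(\tfrac14+\tfrac s2)L(\tfrac12+s,\chi)=\varepsilon_\chi\Lambda(\tfrac12-s,\overline\chi).
\]
We write $\sum^\flat$ for a sum over these characters and $\phi^\flat(q)$ for their number. Fix a smooth function $\Psi$ supported in $[1,2]$. For $\bz\in\mathbb C^8$ let
\[
\mathcal M(\bz)=\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\bmod q}\int_{-\infty}^\infty\prod_{j=1}^4\Lambda(\tfrac12+z_j+it,\chi)\prod_{j=5}^8\Lambda(\tfrac12-z_j-it,\overline\chi)\,dt.
\]
Given $S\subset\{1,\dots,8\}$, put $\varsigma_j=1$ for $j\in S$ and $\varsigma_j=-1$ otherwise, and write $m_S=\prod_{j\in S}m_j$. For $|S|=4$ define
\[
\mathcal Z_S(q;\bz)=\prod_{j=1}^8\Big(\frac q\pi\Big)^{\varsigma_jz_j/2}\Gamma\Big(\frac14+\frac{\varsigma_jz_j}2\Big)\sum_{\substack{m_S=m_{S^c}\\(m_S,q)=1}}\prod_{j=1}^8m_j^{-1/2-\varsigma_jz_j}.
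\]
The last sum is $\prod_{j\in S,k\notin S}\zeta(1+z_j-z_k)$ times an Euler product that converges absolutely for $|\re z_j|<1/8$. The prediction of \cite{CFKRS} is the sum of seventy terms
\[
\mathcal Z(q;\bz)=\sum_{|S|=4}\mathcal Z_S(q;\bz).
\]
It is symmetric in $\bz$, so the simple poles along $z_j=z_k$ cancel.

\begin{thm}\label{thm:main}
There is an absolute constant $\delta>0$ such that, uniformly for $\re z_j\ll1/\log Q$,
\[
\mathcal M(\bz)=\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)\int_{-\infty}^\infty\mathcal Z(q;z_1+it,\dots,z_8+it)\,dt+O\Big(\frac{Q^2}{(\log Q)^\delta}\Big).
\]
\end{thm}

At $\bz=0$ the integral is $P_q(\log q)$, where $P_q$ is the polynomial of degree $16$ predicted in \cite{CFKRS}. Its coefficients depend on the primes dividing $q$, and the leading one contains the factor $24024/16!$ found in \cite{CL,CLMR8}.

\begin{cor}
We have
\[
\sum_q\Psi\Big(\frac qQ\Big)\sumb_{\chi\bmod q}\int_{-\infty}^\infty|\Lambda(\tfrac12+it,\chi)|^8dt=\sum_q\Psi\Big(\frac qQ\Big)\phi^\flat(q)P_q(\log q)+O\Big(\frac{Q^2}{(\log Q)^\delta}\Big).
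\]
\end{cor}

\begin{rem}
The size $Q^2$ is a real barrier. The eighth moment contains Dirichlet polynomials of length $Q^2$, for which the complementary divisor is no smaller than the modulus. The large sieve, or even square-root cancellation for every character, bounds their contribution only by $O(Q^2)$. That is the size of the constant term of $P_q$ after summation. For fixed distinct imaginary shifts it is the size of the entire main term.
\end{rem}

\begin{rem}
We do not remove the $t$-average, a problem raised in \cite{CLMR8}, and we do not obtain the power saving conjectured in \cite{CFKRS}. Our $\delta$ is very small and we have not tried to optimize it.
\end{rem}

\section{A sketch of the proof}

The moment is the Laplace transform of an average of products of eight character sums, of lengths $Q^{1/2}e^{-u_j}$ with $\sum u_j=0$. We first apply a differential operator in the $u_j$, which multiplies $\mathcal M(\bz)$ by a high power of the Vandermonde determinant. This removes the poles of every $\mathcal Z_S$. It also removes the off-diagonal main terms, so we never compute any. When $\bu$ is far from the origin, the complementary divisor trick of \cite{CIS,CLMR8} then shows that only the diagonal survives. The remaining range of $\bu$ is so small that dividing by the Vandermonde at the end costs little.

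Near $\bu=0$ we dualize two of the eight sums and are left with, roughly,
\begin{equation}\label{eq:sketch}
\sum_{n\asymp Q}\frac{\alpha_n}{\sqrt n}\sum_{a,b\asymp Q^{3/2}}A_aB_b\sum_{q\asymp Q}S(a\overline n,b;q).
\end{equation}
Here $A$ and $B$ are ternary divisor sums of norm about $1$, and $\alpha_n$ counts the divisors of $n$ near $\sqrt n$ with a weight of mean zero. As in \cite{CLMR6}, we apply Kuznetsov's formula at level $n$. By Cauchy--Schwarz, \eqref{eq:sketch} is at most $Q\sum_n|\alpha_n|\QQ_n$, where $\QQ_n\ge0$ is a sixth moment of $\mathrm{GL}(2)$ forms of level $n$.

Such moments were bounded on average over the level, up to $Q^\varepsilon$, in \cite{BHKM}. We need more precision. Using the complementary level trick of \cite{BCL}, we show that $\QQ_n$ has essentially bounded mean and is evenly distributed over the multiples of small integers.

The saving now comes from the anatomy of integers. The $\ell^2$ mass of $\alpha_n$ lies on the integers with about $2\log\log Q$ prime factors, so the large sieve saves a power of $\log Q$ on the other integers. On this sparse set the $\ell^1$ mean of $\alpha_n$ is small. It remains small when $|\alpha_n|$ is replaced by a Hooley function of the smooth part of $n$, and that majorant can be summed against $\QQ_n$ with a sieve. Gaining logarithms from absolute values in this way is reminiscent of Holowinsky's work \cite{Ho}. Hooley functions with oscillating weights were studied in \cite{BT}, and our use of their moments follows \cite{HT}.

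We fix a large integer $I$, then a large even integer $J$, then a small $\varepsilon_0>0$. All three are absolute. Implied constants may depend on them and on $\Psi$. The letter $C$ denotes constants that are independent of them. We put
\[
\LL=\log\log Q,\qquad U=(\log Q)^{\varepsilon_0},\qquad D=e^U.
\]
A quantity is \emph{negligible} if it is $O_B(Q^2(\log Q)^{-B})$ for every $B$. For vectors, $|\cdot|$ is the maximum norm, and $\tau$ is the divisor function.

\section{Large sieve and upper bounds for Dirichlet polynomials}

We use the large sieve \cite[Theorem 7.13]{IK} and the bound of \cite[Proposition 3.2]{CLMR8}. A star restricts a sum to primitive characters.

\begin{lemma}\label{lem:ls}
For $F,M,T\ge1$ and $0\le c\le1/100$,
\begin{gather*}
\sum_{f\le F}\ \sumstar_{\psi\bmod f}\Big|\sum_{m\le M}a_m\psi(m)\Big|^2\le(F^2+M)\sum_m|a_m|^2,\\
\sum_{f\le F}\ \sumstar_{\psi\bmod f}\int_{-T}^T|L(\tfrac12+c+it,\psi)|^8dt\ll F^2T^2(\log 3FT)^{16}.
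\end{gather*}
\end{lemma}

For a function $W$ on $\mathbb R^r$ write $W[\bm]=W(\log m_1,\dots,\log m_r)$ and $\widetilde W(\bz)=\int W(\mathbf y)e^{\bz\cdot\mathbf y}d\mathbf y$. A \emph{bump of lengths} $M_1,\dots,M_r$ is a smooth function supported within $O(1)$ of $(\log M_j)_j$, each of whose derivatives is $O(1)$. Let $\Delta(\bz)=\prod_{j<k}(z_j-z_k)$. We call $W$ \emph{admissible} if $W=\Delta(\partial)^JV$ for a bump $V$. Then $\widetilde W(\bz)$ equals $\Delta(\bz)^J\prod M_j^{z_j}$ times an entire function that decays rapidly in vertical strips.

By Fourier series, a bump is a linear combination of products of bumps in any prescribed groups of its variables, with coefficients of bounded $\ell^1$ norm. We call this \emph{separating variables}.

\begin{lemma}\label{lem:pole}
Let $W$ be admissible in $r\le6$ variables, with lengths at most $M^*$. Let $\psi$ be primitive modulo $f$, and let $k,l\ge1$. Factor $m_j=m_j'm_j''$ with $m'_j\mid(kl)^\infty$ and $(m_j'',kl)=1$. Suppose that $c(\bm)=c_0(\bm')\psi(m_1''\cdots m_r'')$, where $|c_0|\le1$ and $c_0(\bm')=0$ unless $k\mid m_1'\cdots m_r'$. Then
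\[
\sum_{\bm}\frac{c(\bm)W[\bm]}{(m_1\cdots m_r)^{1/2+it}}\ll\frac{\tau(kl)^C}{\sqrt k}\,\mathcal I_r(\psi,t),
\]
where
\[
\mathcal I_r(\psi,t)=\int_{-\infty}^\infty\frac{|L(\frac12+it+iy,\psi)|^r}{(1+|y|)^{10}}dy+\mathbf 1_{f=1}\frac{\sqrt{M^*}}{(1+|t|)^{10}}.
\]
\end{lemma}

\begin{proof}
We have $\sum c(\bm)\prod m_j^{-s_j}=G(\mathbf s)\prod L(s_j,\psi)$. Estimating the sum over $\bm'$ trivially shows that $G$ is holomorphic and $\ll\tau(kl)^Ck^{-1/2}$ for $\re s_j\ge\frac12$. Apply Mellin inversion with $s_j=\frac12+it+z_j$, and move the contours one at a time to $\re z_j=0$. There are poles only if $f=1$. Once a residue at $s_j=1$ has been taken, the factor $\Delta(\bz)$ cancels the poles in the other variables. Thus there is at most one residue in each term, and the bound follows.
\end{proof}

Put $\lambda=\LL/I$, and divide the primes into the sets
\[
\mathcal P_i=\{p:\ (i-1)\lambda<\log\log p\le i\lambda\}\qquad(1\le i\le I),
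\]
omitting the lower constraint for $i=1$ and the upper one for $i=I$. For $0\le\re w\le1$ and $w\ne0$, the prime number theorem gives
\begin{equation}\label{eq:pnt}
\sum_{x<p\le y}\frac{\log p}{p^{1+w}}\ll|w|+\frac1{|w|},\qquad\sum_{\substack{x<p\le y\\ \log p>1/|w|}}\frac1{p^{1+w}}\ll\log\log(16+|w|).
\end{equation}

\begin{lemma}\label{lem:norm}
Let $W$ be admissible in $r\le4$ variables, with lengths in $[Q^{1/4},Q]$. Let $c_1,\dots,c_r$ be completely multiplicative and constant on each $\mathcal P_i$, with $|c_j(p)|\le5/4$. Then
\[
\sum_m\frac1m\Big|\sum_{m_1\cdots m_r=m}W[\bm]\prod_jc_j(m_j)\Big|^2\ll\LL^r\exp\Big(\sum_j\sum_{p\le Q}\frac{|c_j(p)|^2-1}p\Big).
\]
If all $c_j=1$, it is enough to assume that $\widetilde W(\bz)\ll_B|\Delta(\bz)|^J(1+|\bz|)^{-B}$ on $\re z_j=1/\log Q$ for every $B$.
\end{lemma}

\begin{proof}
Put $z_j=1/\log Q+it_j$ and $z_j'=1/\log Q+it_j'$. The sum is
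\[
\frac1{(2\pi)^{2r}}\iint\widetilde W(\bz)\overline{\widetilde W(\bz')}\,G(\bz,\overline{\bz'})\prod_{j,k}Z_{jk}(z_j+\overline{z_k'})\,d\bt\,d\bt',
\]
where $Z_{jk}(w)=\exp\big(\sum_pc_j(p)\overline{c_k(p)}p^{-1-w}\big)$ and $G$ is holomorphic and bounded near the imaginary axes. Let $\rho_{jk}=\min(1,|z_j+\overline{z'_k}|)$. We ignore factors of polynomial growth in $\bt,\bt'$, which the weights absorb. Then \eqref{eq:pnt} gives $Z_{jk}\ll\rho_{jk}^{-2}$ and $Z_{jk}'/Z_{jk}\ll\rho_{jk}^{-1}$. Integrate by parts once in each $t_j$ against $M_j^{it_j}$. This gains a factor $(\log Q)^{-r}$.

At each point, choose a bijection $j\mapsto j^*$ greedily, always taking an available pair with least $\rho_{jk}$. Let $\gamma$ be the minimum of $1$ and all the gaps $|t_j-t_{j'}|$ and $|t'_k-t'_{k'}|$. An unmatched pair $(j,k)$ shares an index with a matched pair whose $\rho$ is no larger, so $\rho_{jk}\ge\gamma/2$. The unmatched pairs therefore contribute $O(\gamma^{-28})$. This is absorbed by the factor $\gamma^{J-4}$ from the differentiated Vandermonde determinants.

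The matched pairs contribute
\[
\ll\prod_j\rho_{jj^*}^{-1}\exp\Big(\sum_{p\le Q}\frac{|c_j(p)c_{j^*}(p)|}p\Big).
\]
We have $\sum_j|c_jc_{j^*}|\le\sum_j|c_j|^2$, and each $\rho_{jj^*}^{-1}$ integrates to $O(\LL)$. This proves the first claim. For the second, omit the integration by parts and use $Z_{jk}\ll\rho_{jk}^{-1}$.
\end{proof}

We also record that, for $q\ll Q$ and $\theta=\varepsilon_0/2$,
\begin{equation}\label{eq:rankin}
\sum_{\substack{e\mid q\\ ek>D}}\frac{\mu^2(e)\tau(e)^C}e\le\Big(\frac kD\Big)^\theta\prod_{p\mid q}\big(1+2^Cp^{\theta-1}\big)\ll k^\theta D^{-\theta/2},
\end{equation}
since the product is $\exp(O((\log Q)^\theta))$. This device comes from \cite[Section 5]{CLMR8}.

\section{The functional equation and initial reductions}

Let $\omega(y)=2\exp(y/2-e^{2y})$ and
\[
\vartheta(u,\chi)=\sum_{m\ge1}\frac{\chi(m)}{\sqrt m}\,\omega\Big(u+\log m-\frac12\log\frac q\pi\Big).
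\]
This is the usual theta function. It satisfies $\int\vartheta(u,\chi)e^{su}du=\Lambda(\frac12+s,\chi)$ and $\vartheta(u,\chi)=\varepsilon_\chi\vartheta(-u,\overline\chi)$. For $\bu\in\mathbb R^8$ define
\[
\Theta(\bu,v)=\sum_q\Psi(qe^{-v})\sumb_{\chi\bmod q}\overline{\varepsilon_\chi}^{\,4}\prod_{j=1}^8\vartheta(u_j,\chi).
\]
We evaluate this and its derivatives at $v=\log Q$, with $\bu$ in the hyperplane $\mathcal H=\{\sum u_j=0\}$. By Fourier inversion,
\[
\mathcal M(\bz)=2\pi\int_{\mathcal H}\Theta(\bu,v)e^{\bz\cdot\bu}\,du_1\cdots du_7.
\]
For any $S\subset\{1,\dots,8\}$ the functional equation gives
\begin{equation}\label{eq:form}
\Theta=\sum_q\sumb_{\chi\bmod q}\varepsilon_\chi^{4-|S|}\sum_{\bm}\frac{\chi(m_S)\overline\chi(m_{S^c})}{\sqrt{m_Sm_{S^c}}}\,\Psi(qe^{-v})\prod_{j=1}^8\omega\Big(\varsigma_ju_j+\log m_j-\frac12\log\frac q\pi\Big).
\end{equation}
For $|S|=4$, let $\mathcal D_S$ be the part of \eqref{eq:form} with $m_S=m_{S^c}$. Write $\partial_j=\partial/\partial u_j$, and put
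\begin{gather*}
\nabla_S=\frac12\sum_j\varsigma_j\partial_j-\partial_v+1,\qquad\mathcal R=\prod_S(\nabla_S+1)\prod_{S\cap S'\ne\emptyset}(\nabla_S+\nabla_{S'})^J,\\
\mathcal E=\Delta(\partial)^J\Big(\Theta-\sum_S\mathcal D_S\Big).
\end{gather*}
Here $S$ and $S'$ run over sets of size four. Both $\mathcal R$ and $\mathcal E$ are symmetric in $\bu$. We call $\bu\in\mathcal H$ \emph{ordered} if $u_1\ge\dots\ge u_8$, and we put $S_0=\{1,2,3,4\}$. Below, $\mathcal R'$ is any fixed polynomial in $\partial_1,\dots,\partial_8,\partial_v$.

\begin{prop}\label{prop:far}
If $\bu$ is ordered and $|\bu|\ge20U$, then $\mathcal R'\Delta(\partial)^J(\Theta-\mathcal D_{S_0})$ is negligible.
\end{prop}

\begin{prop}\label{prop:near}
If $\bu$ is ordered and $|\bu|\le20U$, then $\mathcal R\Delta(\partial)^J\Theta\ll Q^2(\log Q)^{-\delta_1}$, where $\delta_1=1/(13I^3)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming these propositions]
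The Laplace transform of $\Delta(\partial)^J\mathcal D_S$ over $\mathbb R^8$ is $\Delta(\bz)^J\sum_q\Psi(q/Q)\phi^\flat(q)\mathcal Z_S(q;\bz)$. This is holomorphic and decays rapidly for $|\re z_j|\le1/10$. Moving contours in the inversion formula gives
\begin{equation}\label{eq:diag}
\mathcal R'\Delta(\partial)^J\mathcal D_S\ll Q^{2+\varepsilon}\exp\Big(-\frac1{10}\sum_j\Big|u_j-\frac{\varsigma_j}2\log Q\Big|\Big).
\end{equation}
The sum in the exponent is at least $\log Q$ if $|\bu|\le20U$. The same holds if $\bu$ is ordered and $S\ne S_0$, because then $u_j\le u_k$ for some $j\in S$ and $k\notin S$. By symmetry and the two propositions, $\mathcal R'\mathcal E$ is negligible for $|\bu|\ge20U$, and
\[
\mathcal R\mathcal E(\bu,v)\ll e^{2v}v^{-\delta_1}
\]
for all $\bu\in\mathcal H$ and all large $v$.

We remove the factors of $\mathcal R$ one at a time. Up to a scalar, each is $\mathcal T=\partial_{\boldsymbol\gamma}-\partial_v+c$, with $\boldsymbol\gamma\in\mathcal H$, $|\boldsymbol\gamma|=\frac12$ and $c\in\{1,2\}$. For $F=\mathcal R'\mathcal E$,
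\[
F(\bu,v)=e^{cy}F(\bu+y\boldsymbol\gamma,v-y)-\int_0^ye^{cx}(\mathcal TF)(\bu+x\boldsymbol\gamma,v-x)\,dx.
\]
When $|\bu|\le20U$ we take $y=100U$, which makes the first term negligible. Since $c\le2$, each step loses only a factor $O(U)$. Hence $\mathcal E\ll Q^2(\log Q)^{-\delta_1}U^{\deg\mathcal R}$.

For $|\bu|\ge10\log Q$, the decay of $\vartheta$ and \eqref{eq:diag} give $\mathcal E\ll Q^{7/4}e^{-|\bu|/20}$. Therefore, if $\varepsilon_0$ is small enough,
\begin{equation}\label{eq:L1}
\int_{\mathcal H}|\mathcal E|\,|\bu|^{28J}e^{O(|\bu|/\log Q)}\,d\bu\ll Q^2(\log Q)^{-\delta_1/2}.
\end{equation}

Let $E(\bz)$ be $\mathcal M(\bz)$ minus the main term of the theorem. It is holomorphic for $|\re z_j|<1/8$, and near the imaginary axes
\[
\Delta(\bz)^JE(\bz)=2\pi\int_{\mathcal H}\mathcal E(\bu,v)e^{\bz\cdot\bu}d\bu.
\]
Fix $\bz$, put $\mathbf e=(1,2,\dots,8)$, and let $f(s)=\Delta(\bz+s\mathbf e)^JE(\bz+s\mathbf e)$. The polynomial $\Delta(\bz+s\mathbf e)^J$ has $28J$ roots, all with real part $O(1/\log Q)$. The divided difference of $f$ at $0$ and these roots equals $\Delta(\mathbf e)^JE(\bz)$. By the Hermite--Genocchi formula it is also an average of $f^{(28J)}/(28J)!$ over the convex hull of these points. So \eqref{eq:L1} bounds $E(\bz)$, and the theorem follows with $\delta=\delta_1/2$.
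\end{proof}

For both propositions we use a smooth partition $\omega=\sum_{\nu\in\mathbb Z}b_\nu\omega_\nu$. Here $\omega_\nu$ is a bump centred at $-\nu$, with $b_\nu=e^{-\nu/2}$ for $\nu\ge0$ and $b_\nu=e^{-\nu^2}$ for $\nu<0$. This divides the weight in \eqref{eq:form} into \emph{pieces} indexed by $\boldsymbol\nu\in\mathbb Z^8$, with coefficients $b_{\boldsymbol\nu}=\prod b_{\nu_j}$. A piece is a bump in the variables $\log m_j$ and $\log q$, of lengths
\[
M_j=Q^{1/2}e^{-\varsigma_ju_j-\nu_j}\quad\text{and}\quad Q.
\]
On a piece, $\partial_j$ acts as $\varsigma_j\,\partial/\partial\log m_j$. So after applying $\mathcal R'\Delta(\partial)^J$ we may separate variables into groups on which $\varsigma_j$ is constant, and obtain an admissible weight in each group.

If $\bu$ is ordered then $u_1+\dots+u_4\ge\frac12(u_1-u_8)\ge\frac12|\bu|$. For $S=S_0$ it follows that
\begin{equation}\label{eq:lengths}
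M_1M_2M_3M_4,\ M_5M_6M_7M_8\le Q^2e^{-|\bu|/2+\nu^-},\qquad\nu^-=\sum_j\max(0,-\nu_j).
\end{equation}
By Cauchy--Schwarz and the large sieve, the pieces with $|\boldsymbol\nu|>U$ then make a negligible total contribution. So do their diagonal parts.

\section{The complementary divisor}

We prove Proposition \ref{prop:far}, following \cite{CIS,CLMR8}. Take $S=S_0$ and a piece with $|\boldsymbol\nu|\le U$, and separate variables. It suffices to show that
\[
\mathcal S=\sum_q\Psi_1(q/Q)\sumb_{\chi\bmod q}\sum_{m,n}A_mB_n\chi(m)\overline\chi(n)
\]
differs negligibly from its diagonal. Here $\Psi_1$ is smooth and supported on $x\asymp1$, and $A_m=m^{-1/2}\sum_{m_1\cdots m_4=m}W[\bm]$ with $W$ admissible. The sequence $B_n$ is built in the same way from $m_5,\dots,m_8$.

The sequences are supported on $m\asymp M$ and $n\asymp N$, where $M,N\le Q^2D^{-6}$ by \eqref{eq:lengths}. We may assume that all $M_j\gg1$. Since $\bu$ is ordered, $M_iM_j\le QD^2$ for $i\le4<j$.

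For $(mn,q)=1$ the character sum is $\frac12\sum_\pm\sum_{dr=q,\ r\mid m\mp n}\mu(d)\phi(r)$. Write $\phi(r)=\sum_{al=r}\mu(a)l$, and detect $(m,n,l)=1$ by M\"obius inversion, with $l=bk$. This gives
\begin{equation}\label{eq:als}
\mathcal S=\frac12\sum_\pm\sum_{d,a,b}\mu(d)\mu(a)\mu(b)\sum_kbk\,\Psi_1\Big(\frac{dabk}Q\Big)\mathcal C(ak;0,0),
\end{equation}
where
\[
\mathcal C(r;t,t')=\sum_{\substack{m\equiv\pm n\ (br)\\ b\mid m,\ (mn,da)=1}}A_mB_nm^{-it}n^{-it'}.
\]
Sort the terms by $g=(m/b,r)$, and detect the congruence between $m/bg$ and $n/bg$ with characters modulo $r/g$. Lemma \ref{lem:pole} gives
\[
\mathcal C(r;t,t')\ll\frac{\tau(dab)^C}{b\,\phi(r)}\,\mathcal A(r;t,t'),\qquad\mathcal A(r;t,t')=\sum_{f\mid r}\tau(r/f)^C\sumstar_{\psi\bmod f}\mathcal I_4(\psi,t)\mathcal I_4(\overline\psi,t').
\]
The two values of $M^*$ here have product at most $QD^2$. By Lemma \ref{lem:ls}, for $1\le R,T\le Q^2$,
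\begin{gather}
\sum_{r\le R}\mathcal A(r;0,0)\ll(R^2+RQ^{1/2}D)(\log Q)^C,\label{eq:A0}\\
\iint\sum_{r\le R}\frac{\mathcal A(r;t,t')\,dt\,dt'}{(1+|t|/T)^{10}(1+|t+t'|)^{10}}\ll(R^2T^2+RQ^{1/2}D)(\log Q)^C.\label{eq:A1}
\end{gather}

First consider the terms of \eqref{eq:als} with $dab>D$. Put $r=ak\ll Q/db$, and apply \eqref{eq:rankin} and \eqref{eq:A0}. These terms are
\[
\ll D^{-\theta/2}(\log Q)^C\sum_{db\ll Q}\tau(db)^C(db)^\theta\Big(\frac{Q^2}{(db)^2}+\frac{Q^{3/2}D}{db}\Big),
\]
which is negligible. Their part with $m=n$ is $\ll Q^2(\log Q)^C\sum_{dab>D}\tau(b)^C(dab)^{-2}$, which is also negligible. The terms of \eqref{eq:als} with $m\mp n=0$ give the diagonal of $\mathcal S$ up to $O(Q^{1+\varepsilon})$, since $\phi^\flat(q)=\frac12\sum_{dr=q}\mu(d)\phi(r)+O(1)$.

There remain the terms with $dab\le D$ and $m\mp n\ne0$. Write $|m\mp n|=abkh$ and $\Psi_2(x)=x\Psi_1(x)$. The sum over $k$ becomes
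\[
\frac Q{da}\sum_{h\ge1}\ \sum_{\substack{m\equiv\pm n\ (abh)\\ b\mid m,\ (mn,da)=1}}A_mB_n\,\Psi_2\Big(\frac{d|m\mp n|}{hQ}\Big).
\]
Restrict to $H\le h<2H$ and put $T=1+d\max(M,N)/(HQ)$. The sum is empty unless $HT\ll dQD^{-6}$.

Multiply the last factor by smooth cutoffs to $m\asymp M$ and $n\asymp N$, and view it as a function of $(\log m,\log n)$. Its support has measure $O(1/T)$. A derivative in the direction $(1,1)$ costs $O(1)$, and one in the direction $(1,0)$ costs $O(T)$. Its Fourier transform is therefore $\ll T^{-1}(1+|t|/T)^{-10}(1+|t+t'|)^{-10}$. By \eqref{eq:A1} with $R=2aH$, this range of $h$ contributes
\[
\ll\frac Q{da}\cdot\frac{(\tau(dab)\log Q)^C}{aHT}\big(a^2H^2T^2+aHQ^{1/2}D\big)\ll(\tau(dab)\log Q)^CQ^2D^{-6}.
\]
The sum over $H$ and $dab\le D$ is negligible. This proves Proposition \ref{prop:far}.

\section{Splitting the critical sum}

From now on $\bu$ is ordered and $|\bu|\le20U$. Let $\Omega_i(n)$ count the prime factors of $n$ in $\mathcal P_i$, with multiplicity. We call $n$ \emph{typical} if
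\begin{equation}\label{eq:typ}
|\Omega_i(n)-2\lambda|\le\lambda/I
\end{equation}
for every $i\le I$. This set is held fixed when we differentiate in $v$.

In \eqref{eq:form} take $S=\{1,\dots,6\}$, and partition $\omega$ in the last two variables only. Write $\Theta=\mathcal G+\mathcal B$, where $\mathcal G$ consists of the terms in which $m_7m_8$ is typical and $|\nu_7|,|\nu_8|\le\LL/1000$.

\begin{lemma}\label{lem:B}
We have $\mathcal R\Delta(\partial)^J\mathcal B\ll Q^2(\log Q)^{-\delta_1}$.
\end{lemma}

\begin{proof}
The first six theta functions are intact, so we may dualize the fifth and sixth and return to $S=S_0$. Partition the other variables, and discard the pieces with $|\boldsymbol\nu|>U$ as before. All lengths are now $Q^{1/2+o(1)}$.

Separate variables, and apply Cauchy--Schwarz, the large sieve, \eqref{eq:lengths} and Lemma \ref{lem:norm}. A piece with no condition on $m_7m_8$ contributes $\ll b_{\boldsymbol\nu}e^{\nu^-}Q^2\LL^4$. Hence the pieces with $\max(|\nu_7|,|\nu_8|)>\LL/1000$ contribute $\ll Q^2\LL^4(\log Q)^{-1/2000}$.

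In the other pieces $n=m_7m_8$ is not typical. Sort the terms by the first $i$ for which \eqref{eq:typ} fails, and by the direction of failure. Detect the conditions on $\Omega_1,\dots,\Omega_i$ by
\[
\mathbf 1_{\Omega=j}=\int_0^1(\varrho e^{2\pi \sqrt{-1}\,x})^{\Omega-j}dx.
\]
Take $\varrho=1$ for the indices below $i$. For the index $i$, take $\varrho^2=1-\frac1{2I}$ if $\Omega_i$ is too small and $\varrho^2=1+\frac1{2I}$ if it is too large. This expresses the conditions as a superposition of completely multiplicative functions of $n$, with total mass $\ll\LL^I\varrho^{-2\varrho^2\lambda}$. By Lemma \ref{lem:norm}, the previous bound for a piece is multiplied by
\[
\LL^I\exp\big(\lambda(\varrho^2-1-\varrho^2\log\varrho^2)\big)\le\LL^I(\log Q)^{-1/(12I^3)}.\qedhere
\]
\end{proof}

For $\mathcal G$ we need a bound for a Hooley function. Let $w$ be the $J$-th derivative of a bump on $\mathbb R$, and put
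\[
H_w(k)=\sup_u\Big|\sum_{d\mid k}w(\log d-u)\Big|.
\]
Let $\mathcal K$ be the set of $k$ with $\Omega_I(k)=0$ that satisfy \eqref{eq:typ} for all $i<I$.

\begin{lemma}\label{lem:hooley}
We have $\sum_{k\in\mathcal K}H_w(k)/k\ll(\log Q)^{5/3-\log2+C/I}$.
\end{lemma}

What matters is that $5/3-\log2=0.9735\ldots$ is less than $1$.

\begin{proof}
We begin with a combinatorial fact. Let $V\subset\mathbb R^6$ be a subspace of dimension $d$ that contains $(1,\dots,1)$ but no coordinate vector, and let $N(V)=\#(V\cap\{0,1\}^6)$. Then
\begin{equation}\label{eq:comb}
N(V)^2e^{1-d}\le64e^{-2}.
\end{equation}
For $d\le3$ this follows from $N(V)\le2^d$. For $d=5$ the normal vector of $V$ has no zero entry, so $N(V)\le20$ by Erd\H os's theorem \cite{Er}.

For $d=4$ it suffices to show that $N(V)\le12$. Two of the coordinates on $V$ are linear forms in the other four. A linear form with two nonzero coefficients lies in $\{0,1\}$ on at most $12$ points of $\{0,1\}^4$, as one sees by varying those two coordinates. So if $N(V)>12$, each of the two forms is a single coordinate. Then $V$ contains a coordinate vector, a contradiction.

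Turning to the lemma, we may assume that $w$ is real. Let $F_k(u)=\sum_{d\mid k}w(\log d-u)$. Then $H_w(k)^6\ll\int(F_k^6+F_k'^6)$, and the two terms are treated alike. By Fourier inversion,
\[
\int F_k(u)^6du=\frac1{(2\pi)^5}\int_{t_1+\dots+t_6=0}g_{\bt}(k)\prod_j\widehat w(t_j)\,d\bt,\qquad g_{\bt}(k)=\prod_{j=1}^6\sum_{d\mid k}d^{it_j}.
\]
Here $\widehat w(t)\ll|t|^J$, and $\widehat w$ decays rapidly. Also $g_{\bt}(p)=\sum_{\mathbf e\in\{0,1\}^6}p^{i\mathbf e\cdot\bt}$.

For $i<I$, let $V_i$ be the span of the $\mathbf e\in\{0,1\}^6$ with $|\mathbf e\cdot\bt|\le e^{-(i-1)\lambda}$. By \eqref{eq:pnt},
\[
\Big|\sum_{p\in\mathcal P_i}\frac{g_{\bt}(p)}p\Big|\le N(V_i)\lambda+O(\log\log(16+|\bt|)).
\]
Extract the permitted coefficients of $\prod_{p\in\mathcal P_i}\sum_jg_{\bt}(p^j)(y/p)^j$ by Cauchy's formula on the circle $|y|=2/N(V_i)\le1$. Multiplying over $i$, we obtain
\[
\sum_{k\in\mathcal K}\frac{g_{\bt}(k)}k\ll(2+|\bt|)(\log Q)^{2-2\log2+C/I}\prod_{2\le i<I}N(V_i)^{2\lambda}.
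\]

There are $O(1)$ possible flags $V_1\supset\dots\supset V_{I-1}$. In any unit ball of the hyperplane, the $\bt$ with a given flag have measure $\ll\prod_{2\le i<I}e^{(1-\dim V_i)\lambda}$. If $V_i$ contains a coordinate vector, then some $t_j\ll e^{-(i-1)\lambda}$. Thus $\widehat w$ supplies a factor $e^{-J\lambda}$ for every $i\ge2$ with this property. For the other $i$ we use \eqref{eq:comb}. In both cases the index $i$ contributes at most $(64e^{-2})^\lambda$, and so
\[
\sum_{k\in\mathcal K}\frac{H_w(k)^6}k\ll(\log Q)^{4\log2+C/I}.
\]
Rankin's trick with the weight $(2-1/I)^{\Omega(k)}$ gives $\sum_{k\in\mathcal K}1/k\ll(\log Q)^{2-2\log2+C/I}$. H\"older's inequality completes the proof.
\end{proof}

\section{Treatment of $\mathcal G$}

\subsection{The Kuznetsov formula}

We write $\int_{(N)}\cdots d\varphi$ for the sum over orthonormal bases of Maass and holomorphic cusp forms on $\Gamma_0(N)$, together with the integral over the Eisenstein spectrum. The spectral parameter is $t_\varphi$, with $t_\varphi=i(\kappa-1)/2$ in weight $\kappa$. With suitable positive normalizations of the measure and of the Fourier coefficients $\rho_\varphi(a)$, Kuznetsov's formula \cite[Theorem 16.5]{IK} reads
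\begin{equation}\label{eq:kuz}
\sum_{N\mid r}\frac{S(a,b;r)}rF\Big(\frac{4\pi\sqrt{ab}}r\Big)=\int_{(N)}F^+(t_\varphi)\overline{\rho_\varphi(a)}\rho_\varphi(b)\,d\varphi,
\end{equation}
where
\[
F^+(t)=\frac{\pi i}{2\sinh\pi t}\int_0^\infty\big(J_{2it}(x)-J_{-2it}(x)\big)F(x)\frac{dx}x.
\]
It holds for smooth $F$ with $F(0)=F'(0)=0$ whose derivatives of every order $j\ge0$ are $O((1+x)^{-3})$.

We use the bases of \cite[Section 5]{BM} and \cite[Section 8]{Yo}. They are indexed by newforms $\mathfrak f$ of level $N_{\mathfrak f}\mid N$ and divisors $g\mid N/N_{\mathfrak f}$. The Eisenstein newforms have $L$-functions $L(s+it,\psi)L(s-it,\overline\psi)$, and their level is the square of the conductor of $\psi$. One has
\begin{equation}\label{eq:basis}
\rho_\varphi(a)=\varpi_N(\mathfrak f)\sum_{d\mid(g,a)}\xi_{\mathfrak f}(g,d)\sqrt d\,\lambda_{\mathfrak f}(a/d).
\end{equation}
Here $|\varpi_N(\mathfrak f)|^2\ll N^{-1}(N(1+|t_{\mathfrak f}|))^\varepsilon$, while $\xi_{\mathfrak f}(g,d)\ll\tau(g)^C$ is independent of $N$. For the Eisenstein series of level one, more precisely,
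\begin{equation}\label{eq:eis}
|\varpi_N(\mathfrak f)|^2=\frac{\text{const}}{\iota(N)|\zeta(1+2it)|^2},\qquad\xi_{\mathfrak f}(g,d)\ll\tau(g)^C\sqrt{d/g},
\end{equation}
where $\iota(N)=N\prod_{p\mid N}(1+1/p)$.

For $F(x)=x^{1-\beta}J_\mu(x)$ with $0<\re\beta<\mu$, the Weber--Schafheitlin integral \cite[\S13.41]{Wa} gives
\begin{equation}\label{eq:ws}
F^+(t)=2^{-\beta}\Gamma(\beta)\sin\frac{\pi(\beta-\mu)}2\prod_\pm\frac{\Gamma(\frac{\mu+1-\beta}2\pm it)}{\Gamma(\frac{\mu+1+\beta}2\pm it)}.
\end{equation}
In particular $-x^{-3}J_{13}(x)$ has transform $\frac38\prod_{j=5}^8(t^2+j^2)^{-1}$. This is positive on the spectrum except in weights $12$ and $16$. We correct these by adding large multiples of Petersson's formula; compare \cite{BHM,BK}. Thus, with
\[
\mathcal J(x)=-x^{-3}J_{13}(x)+C_0\big(J_{11}(x)+J_{15}(x)\big)
\]
and $C_0$ large, there is a weight $\Xi(t)\asymp(1+|t|)^{-8}$ on the spectrum such that
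\begin{equation}\label{eq:Q}
\begin{split}
\QQ_N(A)&:=\int_{(N)}\Xi(t_\varphi)\Big|\sum_aA_a\rho_\varphi(a)\Big|^2d\varphi\\
&=\frac{C_0}\pi\sum_a|A_a|^2+\sum_{a,a'}\overline{A_a}A_{a'}\sum_{N\mid r}\frac{S(a,a';r)}r\mathcal J\Big(\frac{4\pi\sqrt{aa'}}r\Big)
\end{split}
\end{equation}
for every rapidly decaying sequence $A$. Note that $\QQ_N(A)=\QQ_N(\overline A)\ge0$.

Let $\mathcal W(s,t)$ be the transform of $x^s\mathcal J(x)$. It is holomorphic for $-2\le\sigma=\re s<1$. By \eqref{eq:ws} and Stirling's formula, on the spectrum,
\begin{equation}\label{eq:W}
\mathcal W(s,t)\ll(1-\sigma)^{-1}(1+|s|)^{O(1)}(1+|t|)^{2\sigma-2}.
\end{equation}

\begin{lemma}\label{lem:bil}
Let $(N,e)=1$, and let $F$ be a bump in $\log x$ of length $X$. Then
\[
\sum_{a,b}A_aB_b\sum_{\substack{e\mid r\\(r,N)=1}}\frac{S(a\overline N,\pm b;r)}{r\sqrt N}F\Big(\frac{4\pi\sqrt{ab}}{r\sqrt N}\Big)\ll(X^{-1/2}+X^8)\big(\QQ_{Ne}(A)+\QQ_{Ne}(B)\big).
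\]
\end{lemma}

\begin{proof}
These are the Kloosterman sums of $\Gamma_0(Ne)$ for the cusps $\infty$ and $1/e$, when the scaling matrix at $1/e$ is an Atkin--Lehner operator \cite[Section 2]{KY}. Apply Kuznetsov's formula for this pair of cusps and either sign \cite[Theorem 1]{DI}.

By \cite[Lemma 7.1]{DI} and Selberg's bound for exceptional eigenvalues, the transforms of $F$ are $\ll1+X^{-1/2}$. Their kernels are eigenfunctions of $(x\partial_x)^2\pm x^2$ with eigenvalue $-4t^2$. Integrating by parts with this operator four times shows that the transforms are $\ll(X^{-1/2}+X^8)\Xi(t)$.

Now apply Cauchy--Schwarz. The Atkin--Lehner operator is unitary on each eigenspace, and so is the reflection $z\mapsto-\overline z$ in the non-holomorphic spectrum. Hence both factors are bounded by the form $\QQ_{Ne}$.
\end{proof}

\subsection{The complementary level}

For $\bz\in\mathbb C^3$ let
\[
R(\bz)=\Delta(\bz)^J\prod_{i<j}(1-z_i-z_j)\prod_{i<j}\prod_{i'<j'}(z_i+z_j+z_{i'}+z_{j'})^J.
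\]
In this subsection $\widetilde W=R\widetilde V$, where $V$ is a bump of three lengths $Q^{1/2+o(1)}$. For an integer $h\le Q^{o(1)}$ we put
\begin{equation}\label{eq:Adef}
A_a=a^{-1/2}\sum_{hm_1m_2m_3=a}W[\bm].
\end{equation}

\begin{prop}\label{prop:level}
For $l\le Q^{o(1)}$ and $N_0=Q^{1+o(1)}$,
\[
\sum_{\substack{n\asymp N_0\\ n\text{ typical}}}H_w(n)\,\QQ_{ln}(A)\ll\tau(h)^CN_0(\log Q)^{-1/50}.
\]
\end{prop}

We first localize in frequency. Put $Y=(\log Q)^{1/2000}$. For $\eta\in\mathbb R^3$ let
\[
\widetilde W_\eta(\bz)=(1+|\eta|)^4\,\widetilde W(\bz)\exp\Big(Y^2\sum_j(z_j-i\eta_j)^2\Big),
\]
and define $A^\eta$ by \eqref{eq:Adef} with $W_\eta$ in place of $W$. Then $A=\pi^{-3/2}Y^3\int A^\eta(1+|\eta|)^{-4}d\eta$, so
\begin{equation}\label{eq:packet}
\QQ_N(A)\ll Y^6\int\QQ_N(A^\eta)(1+|\eta|)^{-4}d\eta.
\end{equation}
Moreover, uniformly in $\eta$,
\begin{equation}\label{eq:Weta}
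\widetilde W_\eta(\bz)\ll|\widetilde W(\bz)|(1+|\bz|)^4\exp\big(3Y^2|\re\bz|^2-\tfrac12Y^2|\im\bz-\eta|^2\big).
\end{equation}

\begin{lemma}\label{lem:level}
Let $\Psi_0\ge0$ be smooth with compact support in $(0,\infty)$, and let $N_1=Q^{1+o(1)}$. Uniformly in $\eta$ and $k\le Q^{o(1)}$,
\[
\sum_{k\mid N}\Psi_0\Big(\frac N{N_1}\Big)\QQ_N(A^\eta)=\frac{N_1}k\Big(\kappa_\eta+O\big((\tau(h)\log Q)^CY^{-J}\big)\Big)+O(Q^{4/5}),
\]
where $0\le\kappa_\eta\ll\LL^3$ is independent of $k$.
\end{lemma}

\begin{proof}
The first term of \eqref{eq:Q} gives the main term, and Lemma \ref{lem:norm} bounds $\kappa_\eta$.

In the second term put $r=cN$. For fixed $c$ we then have a smooth sum over $r\equiv0\pmod{kc}$, to which we apply \eqref{eq:kuz} at level $kc$. Let $\Psi_0^*(s)=\int_0^\infty\Psi_0(x)x^{s-1}dx$. By Mellin inversion the result is
\begin{equation}\label{eq:T}
\sum_{c\ge1}\int_{(kc)}\frac1{2\pi i}\int_{(\sigma)}\Psi_0^*(s)\Big(\frac{cN_1}{4\pi}\Big)^s\mathcal W(s,t_\varphi)\overline{\mathsf A(\overline s,\varphi)}\,\mathsf A(s,\varphi)\,ds\,d\varphi,
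\end{equation}
where $\mathsf A(s,\varphi)=\sum_aA^\eta_aa^{-s/2}\rho_\varphi(a)$. We may choose $\sigma\in[-2,1)$ separately for each $c$ and $\varphi$. We ignore polynomial factors in $s$, since $\Psi_0^*$ decays rapidly.

Let $\varphi$ correspond to $(\mathfrak f,g)$, and put $s_j=\frac{1+s}2+z_j$. By \eqref{eq:basis},
\[
\mathsf A(s,\varphi)=\frac{\varpi_{kc}(\mathfrak f)}{h^{(1+s)/2}(2\pi i)^3}\int\widetilde W_\eta(\bz)\,G_g(\mathbf s)\prod_{j=1}^3L(s_j,\mathfrak f)\,d\mathbf s,
\]
where
\[
G_g(\mathbf s)\prod_jL(s_j,\mathfrak f)=\sum_{d\mid g}\xi_{\mathfrak f}(g,d)\sqrt d\sum_{d\mid hm_1m_2m_3}\frac{\lambda_{\mathfrak f}(hm_1m_2m_3/d)}{m_1^{s_1}m_2^{s_2}m_3^{s_3}}.
\]
After division by the three $L$-functions, the inner sum is an Euler product. Its factor at $p\nmid hd$ is
\[
1-\mathbf 1_{p\nmid N_{\mathfrak f}}\big(p^{-s_1-s_2}+p^{-s_1-s_3}+p^{-s_2-s_3}-\lambda_{\mathfrak f}(p)p^{-s_1-s_2-s_3}\big).
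\]
Estimate the other factors trivially, using $|\lambda_{\mathfrak f}(n)|\le\tau(n)n^{1/4}$. This gives $G_g\ll(Qg)^\varepsilon$ for $\re s_j\ge\frac12+\varepsilon$. Suppose now that $\mathfrak f$ is Eisenstein of level one, two of the $s_j$ have real part $1$, and the third has real part $\sigma_0\in[\frac12,1]$. Then \eqref{eq:eis} and $|\lambda_{\mathfrak f}|\le\tau$ give
\begin{equation}\label{eq:G}
G_g\ll\tau(hg)^Ch^{\sigma_0}g^{1/2-\sigma_0}.
\end{equation}

Move the contours to $\re s_j=\frac12+\varepsilon$. There are poles only for the Eisenstein series of level one, at $s_j=1\pm it$. Because of the factor $\Delta(\bz)$, no two variables can use the same pole. Hence $\mathsf A=\mathsf A_0+\mathsf A_1+\mathsf A_2$, where $\mathsf A_j$ collects the terms with $j$ residues. Each $\mathsf A_j$ is entire in $s$.

\emph{Terms without residues.} The fourth powers of $|L(\frac12+\varepsilon+iy,\mathfrak f)|$, summed or integrated over $N_{\mathfrak f}\mid kc$ and $|t_{\mathfrak f}|\le T$, total $\ll(kcT^2)^{1+\varepsilon}(1+|y|)^{O(1)}$. For cusp forms this is the standard consequence of the approximate functional equation and the spectral large sieve \cite[Theorem 2]{DI}. For Eisenstein series it follows from Lemma \ref{lem:ls}. With the convexity bound for the other two factors, we get
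\[
\int_{(kc),\ |t_\varphi|\le T}|\mathsf A_0|^2d\varphi\ll Q^{-3\sigma/2}c^{1/2}T^3(QcT)^\varepsilon.
\]
For $1+|t_\varphi|\asymp T$, choose $\sigma=0$ if $cT^2\le Q^{1/2}$ and $\sigma=-2$ otherwise. By \eqref{eq:W}, the product $\overline{\mathsf A_0}\mathsf A_0$ contributes to \eqref{eq:T}
\[
\ll\sum_c\sum_{T\text{ dyadic}}(cT^2)^{1/2}\min\Big(1,\frac Q{(cT^2)^2}\Big)(QcT)^\varepsilon\ll Q^{3/4+O(\varepsilon)}.
\]

\emph{Terms with one to three residues.} For the Eisenstein series of level one we have $\mathsf A_j\ll Q^{-3\sigma/4+j/4}c^{-1/2}(Qc)^\varepsilon$, up to polynomial factors in $t$. For $j\ge1$ there is also rapid decay in $t$. Near $t=0$ the poles of $\zeta(1\pm2it)$ are cancelled by $\varpi$ and $\Delta$. So every remaining product except $\overline{\mathsf A_2}\mathsf A_2$ contributes $\ll Q^{3/4+O(\varepsilon)}$.

\emph{The term with four residues.} We have $\mathsf A_2=\iota(kc)^{-1/2}B_g(s,t)$. Up to a factor of constant modulus,
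\[
B_g(s,t)=\frac{|\zeta(1+2it)|}{h^{(1+s)/2}}\sum_{(i,j,l)}\int\widetilde W_\eta(\bz)G_g(\mathbf s)\zeta(s_l+it)\zeta(s_l-it)\,ds_l.
\]
Here $(i,j,l)$ runs over the permutations of $(1,2,3)$, with $s_i=1+it$ and $s_j=1-it$. Thus $z_i+z_j=1-s$, and the factor $1-z_i-z_j$ of $R$ shows that $B_g(0,t)=0$.

On the line $\sigma=-\frac14$ everything converges absolutely, and we sum over $c$ first. With $g_1=g/(g,k)$,
\[
\sum_{c:\ g\mid kc}\frac{c^s}{\iota(kc)}=\frac{g_1^s}{\iota(kg_1)}\,\zeta(1-s)\prod_{p\nmid kg_1}\Big(1-\frac{p^{s-1}}{p+1}\Big).
\]
This continues to $\sigma<1$. Its only pole, at $s=0$, is cancelled by $B_g$. Move to $\sigma=1-3/\log Q$, where it is $\ll k^{-1}g^{-3/\log Q}(1+|s|)\log Q$. In both copies of $B_g$ move to $\re z_l=1/\log Q$, so that $\sigma_0=1-1/(2\log Q)$.

All the variables $\bz,\bz'$ of the two copies now have real part $O(1/\log Q)$. They satisfy $z_i+z_j=1-s$ and $z'_{i'}+z'_{j'}=1-\overline s$, and the imaginary parts of these two numbers cancel. Hence
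\[
|z_i+z_j+z_{i'}+z_{j'}|\ll\frac1{\log Q}+|\im\bz-\eta|+|\im\bz'-\eta|.
\]
The $J$-th power of this linear form divides $R(\bz)$. By \eqref{eq:Weta} we therefore gain a factor $Y^{-J}$, while keeping the rapid decay and the factors $\Delta^J$. By \eqref{eq:W} and \eqref{eq:G}, the contribution is
\[
\ll\frac{N_1}k\,(\tau(h)\log Q)^CY^{-J}\sum_g\frac{\tau(g)^C}{g^{1+2/\log Q}}.
\]
The sum over $g$ is $\ll(\log Q)^C$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:level}]
Let $Z=\exp((\log Q)^{1-1/I})$. A typical $n$ equals $kn'$, where $k\in\mathcal K$ and $n'$ has no prime factor up to $Z$. We have $k\le Z^{3\LL}=Q^{o(1)}$ and
\[
H_w(n)\le\tau(n')H_w(k)\le(\log Q)^{3/I}H_w(k).
\]
Majorize the condition on $n'$ by an upper bound sieve $\sum_{j\mid n'}\beta_j$, where $|\beta_j|\le1$, $j\le Z^{10}$ and $\sum\beta_j/j\ll1/\log Z$; see \cite[Lemma 6.3]{IK}. Majorize $n\asymp N_0$ by a smooth weight. Both steps are allowed because $\QQ\ge0$.

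Apply \eqref{eq:packet}, and then Lemma \ref{lem:level} with $N_1=lN_0$ and divisor $lkj$. In the error terms use $H_w(k)\ll\tau(k)$. They total $O(\tau(h)^CN_0/\log Q)$ once $J$ is large. By Lemma \ref{lem:hooley}, the main terms are
\[
\ll Y^6\LL^3(\log Q)^{3/I}\frac{N_0}{\log Z}\sum_{k\in\mathcal K}\frac{H_w(k)}k\ll N_0(\log Q)^{0.003+2/3-\log2+C/I}.
\]
Since $2/3-\log2<-0.026$, this suffices when $I$ is large.
\end{proof}

\subsection{Bounding $\mathcal G$}

By Lemma \ref{lem:B}, Proposition \ref{prop:near} will follow from
\begin{equation}\label{eq:goal}
\mathcal R\Delta(\partial)^J\mathcal G\ll Q^2(\log Q)^{-1/100}.
\end{equation}
Keep $S=\{1,\dots,6\}$ and partition the first six variables. Write $\ell=m_1\cdots m_6$ and $n=m_7m_8$. Then the left side of \eqref{eq:goal} is $\sum b_{\boldsymbol\nu}\mathcal S_{\boldsymbol\nu}$, where
\[
\mathcal S_{\boldsymbol\nu}=\sum_q\sumb_{\chi\bmod q}\overline{\varepsilon_\chi}^{\,2}\sum_{\bm:\ n\text{ typical}}\frac{\chi(\ell)\overline\chi(n)}{\sqrt{\ell n}}\,\Phi(\bm,q)
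\]
and $\Phi$ is $\mathcal R\Delta(\partial)^J$ applied to a piece. Put $x=4\pi\sqrt{\ell/n}/q$. Since $\sum u_j=0$ and $u_7+u_8\le0$, on the support of $\Phi$ we have
\begin{equation}\label{eq:X}
n\asymp N_0\le Qe^{-\nu_7-\nu_8}\le Q\log Q,\qquad x\asymp X=e^{-(\nu_1+\dots+\nu_6-\nu_7-\nu_8)/2}.
\end{equation}

If $|\alpha_n|\le\tau(n)$ and $1\le F\ll Q$, then H\"older's inequality and Lemma \ref{lem:ls} give
\begin{equation}\label{eq:holder}
\sum_{f\le F}\ \sumstar_{\psi\bmod f}\int\frac{|L(\frac12+iy,\psi)|^6}{(1+|y|)^{10}}dy\ \Big|\sum_{n\ll N_0}\frac{\alpha_n\overline\psi(n)}{\sqrt n}\Big|\ll F^{3/2}Q^{1/2}(\log Q)^C.
\end{equation}
With Lemma \ref{lem:pole} this shows that $\mathcal S_{\boldsymbol\nu}\ll Q^2(\log Q)^C$. We may therefore assume $|\boldsymbol\nu|\le U$, so that all $M_j=Q^{1/2+o(1)}$.

\emph{Passing to Kloosterman sums.} For $(n,q)=1$,
\[
\sumb_{\chi\bmod q}\overline{\varepsilon_\chi}^{\,2}\chi(\ell)\overline\chi(n)=\frac1{2q}\sum_\pm\sum_{\substack{dq_1=q\\(d,q_1)=1}}\mu^2(d)c_d(\ell)\phi(q_1)\,S(\ell\,\overline{nd^2},\pm1;q_1),
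\]
where $c_d$ is Ramanujan's sum. By twisted multiplicativity it is enough to check this at prime powers. If $\mathfrak g$ denotes the Gauss sum, then $\sum^*_\chi\mathfrak g(\overline\chi)^2\chi(\ell)$ equals $(p-1)S(\ell,1;p)+c_p(\ell)$ modulo $p$, and $\phi(p^j)S(\ell,1;p^j)$ modulo $p^j$ for $j\ge2$.

Insert
\[
\frac{\phi(q_1)}q=\frac1d\sum_{e\mid q_1}\frac{\mu(e)}e,\qquad c_d(\ell)=\sum_{d'\mid(d,\ell)}d'\mu(d/d'),
\]
and put $N=nd^2/d'$. The Kloosterman sum is then $S((\ell/d')\overline N,\pm1;q_1)$. Detect $d'\mid\ell$ by
\[
\mathbf 1_{d'\mid m_1\cdots m_6}=\mu(d')\sum_{[d_1,\dots,d_6]=d'}\prod_j\mu(d_j)\mathbf 1_{d_j\mid m_j}.
\]
Write $\ell/d'=a_0b_0$ with $b_0=\prod_{j=4}^6(m_j/d_j)$. The M\"obius inverse of Selberg's identity is
\[
S(a_0b_0\overline N,\pm1;q_1)=\sum_{g\mid(a_0,b_0,q_1)}\mu(g)\,g\,S\Big(\frac{a_0}g\overline N,\pm\frac{b_0}g;\frac{q_1}g\Big).
\]
Detect $g\mid a_0$ and $g\mid b_0$ by the same inclusion--exclusion.

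After renaming variables, $\mathcal S_{\boldsymbol\nu}$ is a sum over squarefree $d,e,g$ with $(d,g)=1$ of $O(\tau(dg)^C)$ terms, each a bounded multiple of
\begin{equation}\label{eq:term}
\frac1{deg}\sum_{\substack{\bm:\ n\text{ typical}\\(n,dg)=1}}\ \sum_{\substack{e'\mid r\\(r,N)=1}}\frac{q\,\Phi(k_1m_1,\dots,k_6m_6,m_7,m_8,q)}{\sqrt{ab}}\cdot\frac{S(a\overline N,\pm b;r)}{r\sqrt N}.
\end{equation}
Here $q=dgr$, $e'=e/(e,g)$, $a=hm_1m_2m_3$ and $b=h'm_4m_5m_6$. The integers $k_j,h,h'$ divide $(dg)^6$. Since $\ell=d'g^2ab$, we have $x=4\pi\sqrt{ab}/(r\sqrt N)$.

\emph{The terms with $deg>D$.} Separate $\Phi$ into an admissible weight in six variables, a function of $m_7,m_8$, and a function of $q$. We have
\[
S(a\overline N,b;r)=\frac1{\phi(r)}\sum_{\chi\bmod r}\chi(N)\mathfrak g(\chi,a)\mathfrak g(\chi,b),\qquad\mathfrak g(\chi,a)=\sum_{y\bmod r}\chi(y)e^{2\pi iay/r}.
\]
If $\chi$ is induced by $\psi$ modulo $f$ and $r=fr_0$, then
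\[
\mathfrak g(\chi,a)=\mathfrak g(\psi)\sum_{k\mid(a,r_0)}k\,\mu(r_0/k)\psi(r_0/k)\overline\psi(a/k).
\]
By Lemma \ref{lem:pole}, the weighted sum of $\mathfrak g(\chi,a)\mathfrak g(\chi,b)/\sqrt{ab}$ over $m_1,\dots,m_6$ is $\ll r\,\tau(r_0)^C\mathcal I_6(\overline\psi,0)$.

Also $q/(deg\,r\sqrt N)\le1/(e\sqrt n)$. Sum over $e\mid q$ by \eqref{eq:rankin} and over $f\ll Q/(dgr_0)$ by \eqref{eq:holder}. Bound the polar part of $\mathcal I_6$ trivially. The total is
\[
\ll D^{-\theta/2}(\log Q)^C\sum_{dgr_0\ll Q}\tau(dgr_0)^C(dg)^\theta\Big(\frac{Q^2}{(dgr_0)^{3/2}}+Q^{3/4+\varepsilon}\Big),
\]
which is negligible.

\emph{The terms with $deg\le D$.} Use $\log m_1,\dots,\log m_8$ and $\log x$ as coordinates, and let $\delta_j$ be the derivative in $\log m_j$ with $x$ fixed. On a piece and its derivatives,
\[
q\partial_q=-\partial_v-\tfrac12\sum_j\varsigma_j\partial_j,\qquad\delta_j=\varsigma_j\big(\partial_j+\tfrac12q\partial_q\big).
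\]
So for any such function $\Phi_0$ and $i<j\le6$,
\[
(\delta_i+\delta_j)(q\Phi_0)=q\,\nabla_{\{i,j,7,8\}}\Phi_0,\qquad(\delta_i-\delta_j)(q\Phi_0)=q(\partial_i-\partial_j)\Phi_0.
\]
Likewise $(\delta_7-\delta_8)(q\Phi_0)=q(\partial_8-\partial_7)\Phi_0$. By the definition of $\mathcal R$, it follows that $(q/Q)\Phi$ is obtained from a bump by applying
\[
R(-\delta_1,-\delta_2,-\delta_3)\,R(-\delta_4,-\delta_5,-\delta_6)\,(\delta_7-\delta_8)^J.
\]

Separate this bump into the groups $(m_1,m_2,m_3)$, $(m_4,m_5,m_6)$, $m_7$, $n$ and $x$. The first two groups give sequences $A$ and $B$ of the form \eqref{eq:Adef}. The weight in $\log m_7$ is a $J$-th derivative $w$, so the sum over $m_7\mid n$ is at most $H_w(n)$. The sum over $r$ is empty unless $(N,e')=1$.

Apply Lemma \ref{lem:bil}, and then Proposition \ref{prop:level} with $l=e'd^2/d'$. This bounds \eqref{eq:term} by
\[
\ll\frac{\tau(dg)^C}{deg}\,QN_0(X^{-1/2}+X^8)(\log Q)^{-1/50}.
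\]
Summing over $deg\le D$ costs a factor $U^C$.

Finally we sum over $\boldsymbol\nu$ with the coefficients $b_{\boldsymbol\nu}$, using \eqref{eq:X}. The sums over $\nu_1,\dots,\nu_6$ converge. Each of the sums over $\nu_7$ and $\nu_8$ is $\ll\sum_{\nu\le\LL/1000}e^{5\nu/2}\ll(\log Q)^{1/400}$. Altogether
\[
\mathcal R\Delta(\partial)^J\mathcal G\ll Q^2U^C(\log Q)^{-1/50+1/200}.
\]
For small $\varepsilon_0$ this gives \eqref{eq:goal}. Proposition \ref{prop:near}, and with it Theorem \ref{thm:main}, is proved.

\end{document}
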